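\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem{defi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{{\rm N}}
\newcommand{\id}{{\rm Id}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\CP}{C_{\rm P}}
\newcommand{\CL}{C_{\rm lin}}
\newcommand{\ps}[2]{\langle #1\,|\,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Dom}{Dom}

\title[Spectral gap of matrix weights and compactness for $\dbar$]{On the spectral gap of matrix-valued log-concave weights and compactness in the $\dbar$-Neumann problem}
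\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether linear functions detect the spectral gap, as in the Kannan-Lov\'asz-Simonovits conjecture, when the log-concave weight takes values in $d\times d$ matrices. They do, up to the scalar constant and a factor $d$, and this factor is optimal. We also answer the corresponding question of D'Angelo and Fu-Straube for $\dbar$: on every bounded pseudoconvex domain, the $\dbar$-Neumann operator is compact if and only if the Hankel operators with symbols $\overline z_j$ are compact.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper starts from the variance inequality for matrix weights proved by Cordero-Erausquin~\cite{CE}. That inequality bounds the variance in terms of the inverse of a curvature, and it gives no spectral gap when the curvature degenerates. We want to know what governs the variance in that case. We ask the same about its complex counterpart, H\"ormander's $\dbar$-estimate.

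For a scalar log-concave weight, the expected answer is the conjecture of Kannan, Lov\'asz and Simonovits (KLS)~\cite{KLS}: up to a universal constant, the worst test functions in the Poincar\'e inequality are linear. The question makes sense for matrices. Let $g$ be an integrable $C^2$ function on $\R^n$ with values in the positive symmetric $d\times d$ matrices. For $F:\R^n\to\R^d$ put
$$\Var_g(F)=\min_{u\in\R^d}\int_{\R^n}\|F-u\|_g^2\,dx,\qquad \en_g(F)=\sum_{j=1}^n\int_{\R^n}\|\partial_jF\|_g^2\,dx,$$
where $\|u\|_g^2=\ps{gu}{u}$. The Poincar\'e constant $\CP(g)$ is the best constant in $\Var_g(F)\le C\,\en_g(F)$. We write $\CL(g)$ for the best constant when only linear maps $F$ are allowed, so that $\CL(g)\le\CP(g)$. If $d=1$, then $\CL(g)$ is the operator norm of the covariance matrix.

Let $K(n,d)$ be the supremum of $\CP(g)/\CL(g)$ over the weights that are \NN-log-concave, that is, log-concave in the sense of Nakano. This notion is due to Raufi~\cite{R} and is recalled in \S2. The KLS conjecture says that $K(n,1)$ is bounded, and Klartag~\cite{K} proved that $K(n,1)\le C\log(n+1)$.

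\begin{theo}[KLS inequality for matrix weights]\label{kls}
For all $n,d\ge1$,
$$d\le K(n,d)\le 10^{12}\,d\,K(n,1).$$
In particular, every integrable \NN-log-concave weight satisfies $\CP(g)\le C\,d\log(n+1)\,\CL(g)$, with $C$ universal.
\end{theo}

So the literal matrix version of the conjecture is false, already on the real line. The loss is a factor $d$ and no more: the scalar conjecture is equivalent to $K(n,d)$ being of order $d$, uniformly in $n$. We know of no earlier bound for $K(n,d)$ with $d>1$. The matrix Poincar\'e inequalities behind the recent proof of the Matrix Spencer conjecture~\cite{AS,BK}, for instance, require a positive lower bound on the curvature. The usual scalar tools are not available, since the functions $\ps{gu}{u}$ need not be log-concave and the associated heat flow has no maximum principle in general.

In the complex setting, $\dbar$ replaces the gradient and holomorphic functions replace the constant vectors, so that $d$ is now infinite. Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain and let $1\le q\le n$. Denote by $\Box_q$ the $\dbar$-Neumann Laplacian on $(0,q)$-forms, by $N_q$ its inverse, and by $S_q=\dbar^*N_q$ the operator giving the minimal solution of $\dbar u=\omega$. The analogue of testing on linear functions is to restrict $S_q$ to the space $\mathcal B_q$ of square integrable $(0,q)$-forms with holomorphic coefficients. Indeed, if $P$ is the Bergman projection and $f$ is holomorphic and square integrable, then
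\begin{equation}\label{hankel}
S_1(f\,d\overline z_j)=\overline z_jf-P(\overline z_jf)=:H_{\overline z_j}f,
\end{equation}
which is the Hankel operator with symbol $\overline z_j$.

Compactness of $N_1$ implies that of these Hankel operators (see~\cite{CD}). D'Angelo, and Fu and Straube, asked whether the converse holds; see~\cite{FS2,CS1}. It does for convex domains~\cite{FS1} and for smooth pseudoconvex Hartogs domains in $\C^2$~\cite{SaZ}, and it fails without pseudoconvexity~\cite{CS1}. It is also known in higher degree if one tests on all $\dbar$-closed forms~\cite{CS2}. To our knowledge the general case has remained open. We settle it in every degree, in a quantitative form, with no regularity assumption on the boundary.

Let $\mathcal N(\lambda)$ be the dimension of the spectral subspace of $\Box_q$ for $[0,\lambda]$. Let $\nu(s)$ be the least codimension of a closed subspace of $\mathcal B_q$ on which $S_q$ has norm at most $s$. Both numbers may be infinite.

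\begin{theo}[Spectral comparison for $\dbar$]\label{dbar}
There are constants $c_n,C_n>0$ such that, for every pseudoconvex domain $\Omega\subset\C^n$ of diameter at most $1$, every $1\le q\le n$ and every $\lambda\ge1$,
$$\nu(\lambda^{-1/2})\le\mathcal N(\lambda)\le C_n\,\lambda^n\,\nu\big(c_n\lambda^{-(n+4)/2}\big).$$
Consequently, on every bounded pseudoconvex domain, $N_q$ is compact if and only if the restriction of $S_q$ to $\mathcal B_q$ is compact. Likewise, $N_q$ lies in some Schatten class if and only if this restriction does.
\end{theo}

\begin{coro}\label{cor}
On a bounded pseudoconvex domain in $\C^n$, the following are equivalent.
\begin{enumerate}
\item[a)] The operator $N_1$ is compact.
\item[b)] The Hankel operators $H_{\overline z_1},\ldots,H_{\overline z_n}$ are compact.
\item[c)] For every $j$, multiplication by $z_j$ on the Bergman space commutes with its adjoint modulo compact operators.
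\end{enumerate}
\end{coro}

When the boundary is smooth, compactness of $N_1$ implies that $N_1$ preserves smoothness up to the boundary~\cite{KN}. So c), which involves holomorphic functions only, implies global regularity. Also, Fu~\cite{Fu} proved that a smooth bounded pseudoconvex domain in $\C^2$ has finite type if and only if $\mathcal N(\lambda)$, for $q=1$, grows at most polynomially. By Theorem~\ref{dbar}, this happens exactly when $H_{\overline z_1}$ and $H_{\overline z_2}$ lie in some Schatten class.

The upper bound in Theorem~\ref{kls} is obtained in three steps.
\begin{enumerate}
\item[i)] Show that $\CP(g)$ is detected by one family of polynomials, the Appell polynomials of $g$.
\item[ii)] Attach to $g$ an ordinary log-concave random vector $Y$ in $\R^n$. It is the sum of the $d$ points of a determinantal process, and its log-concavity comes from the matrix Pr\'ekopa theorem of~\cite{R,CE}.
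\item[iii)] Show that the Appell polynomials of $g$ are orthogonal projections of those of $Y$, and apply the scalar Poincar\'e inequality to $Y$.
\end{enumerate}
When $g$ is diagonal, $Y$ is just the sum of $d$ independent vectors with densities proportional to the diagonal entries.

Applying the Poincar\'e inequality to the derivatives in Bochner's formula is a familiar idea, see~\cite{BC,K}. The scalar case of step i), and the scheme of its proof by repeated differentiation and dyadic symmetrization, are not ours. They come from 2026 preprints on the KLS conjecture by Song and Zhang~\cite{SZ} and by Bizeul, Klartag and Lehec~\cite{BKL}, which also announce that $K(n,1)$ is bounded. We quote these two works from memory, so we use no statement from them and prove step i) in full. The identity in step iii) is Thouless' parametrization of Slater determinants~\cite{T}. The proof of Theorem~\ref{dbar} splits Lebesgue measure into weights of large curvature, in the spirit of Eldan's localization~\cite{E}.

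Section \S2 contains the notation and the example giving $K(n,d)\ge d$. Step i) is carried out in \S3, and steps ii) and iii) in \S4. Section \S5 treats $\dbar$ and can be read on its own.

\section{\NN-log-concave weights and their Poincar\'e constant}

We write $\ps{u}{v}_g=\ps{gu}{v}$ and $\theta^g_{j,k}=\partial_k(g^{-1}\partial_jg)$. The canonical basis of $\R^d$ is $e_1,\ldots,e_d$, and $|\cdot|$ is the Euclidean norm on tensors.

\begin{defi}[\cite{R,CE}]
A $C^2$ weight $g$ is \emph{\NN-log-concave} if, at every point and for all $u_1,\ldots,u_n\in\R^d$,
\begin{equation}\label{nak}
\sum_{j,k=1}^n\ps{\theta^g_{j,k}u_j}{u_k}_g\le-t\sum_{j=1}^n\|u_j\|_g^2
\end{equation}
holds with $t=0$. It is \emph{uniformly} \NN-log-concave if~\eqref{nak} holds with some $t>0$.
\end{defi}

Three operations preserve \NN-log-concavity.
\begin{enumerate}
\item[(1)] Replacing $g(x)$ by $M^Tg(\rho x)M$, with $M$ invertible and $\rho>0$. This divides both $\CP$ and $\CL$ by $\rho^2$. In particular we can always assume that $\int g=\id$.
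\item[(2)] Multiplying $g$ by $e^{-\varphi}$, with $\varphi$ convex and $C^2$. This subtracts $(\partial_j\partial_k\varphi)\id$ from $\theta^g_{j,k}$. Thus $e^{-t|x|^2/2}g$ satisfies~\eqref{nak}.
\item[(3)] Forming the tensor product $g_1(x)\otimes g_2(y)$. The mixed curvature terms vanish, and the others are $\theta^{g_1}_{j,k}\otimes\id$ and $\id\otimes\theta^{g_2}_{j,k}$.
\end{enumerate}
We shall also use the matrix Pr\'ekopa theorem~\cite{R,CE}: if $G(y,x)$ is \NN-log-concave, and integrable in $x$ for every $y$, then $y\mapsto\int G(y,x)\,dx$ is \NN-log-concave.

Let $H=L^2(g)$, with norm $\|\cdot\|$, and let $\Pi$ be the orthogonal projection onto the constants. If $\int g=\id$, the constants form an isometric copy of $\R^d$ and $\Pi F=\int gF$. The form $\en=\en_g$ is closed on the space $\mathcal D$ of functions $F\in H\cap H^1_{loc}$ with $\en(F)<\infty$, and this is the class of test functions for $\CP(g)$. We denote by $L$ the associated nonnegative self-adjoint operator. On $C_c^\infty$ it is given by $LF=-\Delta F-\sum_j(g^{-1}\partial_jg)\partial_jF$.

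\begin{fact}\label{bochner}
Assume~\eqref{nak} with $t\ge0$. If $F\in\Dom(L)$, then $\partial_jF\in\mathcal D$ for every $j$, and
$$\sum_{j=1}^n\en(\partial_jF)+t\,\en(F)\le\|LF\|^2.$$
In particular $\CP(g)\le1/t$ when $t>0$.
\end{fact}

\begin{proof}
For $F\in C_c^\infty$ this follows from the Bochner identity of~\cite[\S3]{CE},
$$\|LF\|^2=\sum_{j,k}\|\partial_j\partial_kF\|^2-\int\sum_{j,k}\ps{\theta^g_{j,k}\partial_jF}{\partial_kF}_g\,dx.$$
Since $\en$ is closed, it remains to see that $C_c^\infty$ is a core for $L$. Let $G\in H$ be orthogonal to $(L+1)C_c^\infty$. Then $\Delta(gG)=\sum_j\partial_j((\partial_jg)G)+gG$ in the sense of distributions, so $G\in H^1_{loc}$. Testing the equation on $\eta^2G$, for a scalar $\eta\in C_c^\infty$, gives
$$\en(\eta G)+\|\eta G\|^2=\int|\nabla\eta|^2\|G\|_g^2\,dx.$$
Dilating a fixed cut-off function $\eta$, we get $G=0$. Finally, $t\,\en(F)\le\|LF\|^2$ shows that $L$ has no spectrum in $(0,t)$, and the kernel of $L$ consists of the constants.
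\end{proof}

We now prove the lower bound in Theorem~\ref{kls}. The idea is to create one direction of very slow decay in $d$ small steps, each of which is hardly seen by linear functions.

\begin{example}[The factor $d$ is necessary]
Let $n=1$. Suppose that $W(x)$ is a smooth symmetric matrix function with $W'\succeq0$. Let $\Phi$ be an invertible solution of $\Phi'=-W\Phi$ and put $g=\Phi^T\Phi$. Then $g^{-1}g'=-2\Phi^{-1}W\Phi$ and
$$g\,\theta^g_{1,1}=-2\,\Phi^TW'\Phi,$$
so $g$ is \NN-log-concave. The map $F\mapsto\psi=\Phi F$ is an isometry from $L^2(g)$ onto $L^2(\R,\R^d)$. It sends the constants to the solutions of $\psi'+W\psi=0$, and $\en(F)=\int|\psi'+W\psi|^2$.

We first take for $W$ a step function. For $1\le k\le d$ let $w_k=1/(2\sqrt k)$. Put $\sigma_1=1$, $s_1=e_1$ and, for $k\ge2$,
$$\sigma_k=\frac{2(w_{k-1}-w_k)}{(1+w_{k-1})(1-w_k)},\qquad s_k=\sqrt{1-\sigma_k}\,s_{k-1}+\sqrt{\sigma_k}\,e_k.$$
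The denominator is at least $3/4$, and $w_{k-1}-w_k\le8w_k^3/(1+\sqrt2)$. Hence $\sigma_k\le9w_k^3$ for all $k$, and $\sigma_k<1$ for $k\ge2$.

Let $E_k={\rm span}(e_1,\ldots,e_k)$ and $W_0=-\id$. Let $W_k$ act as $w_k$ on $s_k$, as $1$ on $E_k\cap s_k^\perp$, and as $-1$ on $E_k^\perp$. Clearly $W_1\succeq W_0$. For $k\ge2$, the difference $W_k-W_{k-1}$ vanishes on the orthogonal of the plane spanned by $s_{k-1}$ and $e_k$. In this plane its trace is $2+w_k-w_{k-1}>0$, and its determinant is
$$2(w_k-w_{k-1})+\sigma_k(1+w_{k-1})(1-w_k)=0.$$
So $W_k\succeq W_{k-1}$. Given $\ell>0$, let $W$ be the step function that jumps from $W_{k-1}$ to $W_k$ at $k\ell$, for $k=1,\ldots,d$.

Let $\psi_k$ solve $\psi'+W\psi=0$ with $\psi_k(k\ell)=e_k$. To the left of $k\ell$ it equals $e^{x-k\ell}e_k$, so the $\psi_k$ form a basis of solutions. Where $W=W_j$ with $j\ge k$, it stays in $E_j$, on which $W_j\succeq w_d\id$. Therefore $|\psi_k(k\ell+x)|\le e^{-w_d|x|}$ for all $x$. Moreover
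$$|\psi_k(k\ell+x)|^2=(1-\sigma_k)e^{-2x}+\sigma_ke^{-2w_kx}\qquad(0\le x\le\ell).$$
As $\ell\to\infty$, the Gram matrices of the families $(\psi_k)$ and $((x-k\ell)\psi_k)$ thus tend to diagonal matrices. The diagonal entries of the first limit are at least $1$. Those of the second are at most $\frac12+\sigma_k/(4w_k^3)\le\frac{11}4$. So we can fix $\ell$ such that, for every nonzero $(c_k)\in\R^d$,
\begin{equation}\label{gram}
\int\Big|\sum_kc_k(x-k\ell)\psi_k\Big|^2dx<3\int\Big|\sum_kc_k\psi_k\Big|^2dx.
\end{equation}

Now convolve $W$ with a smooth probability density of small support, and keep the same solutions $\psi_k$ near $-\infty$. The new $W$ is smooth and nondecreasing. It equals $-\id$ near $-\infty$ and $W_d\succeq w_d\id$ near $+\infty$, so $g$ is integrable. By continuous dependence of the solutions, \eqref{gram} still holds if the support is small enough. Since $\sum_kc_k\,k\ell\,\psi_k$ is a solution, \eqref{gram} gives $\CL(g)\le3$.

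On the other hand, take $\psi(x)=\rho^{-1/2}\eta(x/\rho)s_d$, where $\eta\in C_c^\infty(1,2)$ has norm one in $L^2$. As $\rho\to\infty$, its energy tends to $w_d^2$ and its projection on the solutions tends to zero. Hence $\CP(g)\ge w_d^{-2}=4d$.

Both bounds survive multiplication by the standard Gaussian density in $n-1$ further variables. Thus $K(n,d)\ge d$.
\end{example}

\section{Appell polynomials and the spectral gap of matrix weights}

In this section $g$ is uniformly \NN-log-concave, has finite moments of all orders, and satisfies $\int g=\id$. Operators on $H$ act componentwise on $H\otimes(\R^n)^{\otimes k}$. The gradient adds one index, which we place last.

Let $U\in\R^d\otimes\Sym^p(\R^n)$. The \emph{Appell polynomial} $A_pU$ is the unique $\R^d$-valued polynomial such that
$$\nabla^p(A_pU)=U,\qquad \Pi\,\nabla^j(A_pU)=0\quad(0\le j<p).$$
We view $A_p$ as an operator with values in $H$. By definition $\|A_1\|^2=\CL(g)$. We also have $\partial_jA_pU=A_{p-1}U_j$, where $U_j$ is obtained by fixing one index of $U$ equal to $j$. Repeated use of the Poincar\'e inequality therefore gives
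\begin{equation}\label{easy}
\|A_p\|^2\le\CP(g)^{p-1}\,\CL(g).
\end{equation}
The next result is a converse, with a constant that depends neither on $n$ nor on $d$.

\begin{theo}[Polynomial criterion for matrix weights]\label{crit}
There is an integer $p\ge1$ such that
$$\|A_p\|^2>\big(10^{-6}\,\CP(g)\big)^p.$$
\end{theo}

We need one fact from linear algebra. For a set $J$ of indices, $\Sym_J$ denotes the average over the permutations of $J$.

\begin{fact}\label{kneser}
Let $X$ be a tensor with $3p$ indices and entries in a Hilbert space. Assume that $X$ is symmetric in a set $I_0$ of $p$ indices, and also in the remaining $2p$ indices. If $J\supset I_0$ has $2p$ elements, then $|X|\le4^p\,|\Sym_JX|$.
\end{fact}

\begin{proof}
For a set $I$ of $p$ indices, let $X_I$ be the image of $X$ under a permutation taking $I_0$ to $I$. It does not depend on the permutation. For every set $J'$ of $2p$ indices, the sum $\sum_{I\subset J'}X_I$ has norm $\binom{2p}p|\Sym_JX|$.

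If we identify $J'$ with its complement, the square matrix $(1_{I\subset J'})$ is the adjacency matrix of the Kneser graph of $p$-subsets of a $3p$-set. Its eigenvalues are $(-1)^i\binom{2p-i}{p-i}$ for $0\le i\le p$, see~\cite{L}. All have modulus at least $1$. So $\sum_I|X_I|^2\le\sum_{J'}|\sum_{I\subset J'}X_I|^2$, and $\binom{2p}p\le4^p$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Replacing $g$ by $\rho^ng(\rho x)$ divides $\|A_p\|$ by $\rho^p$, so we may assume that $\CP(g)=1$. Let $t>0$ be as in~\eqref{nak}. We suppose that
\begin{equation}\label{small}
\|A_p\|\le\varepsilon^p\quad\textrm{for all }p\ge1,\qquad\varepsilon=10^{-3},
\end{equation}
and look for a contradiction.

The operator $R=\nabla L^{-1}(\id-\Pi)$ has norm at most $1$. If $f\in H$, $h\in\mathcal D$ and $\Pi h=0$, then $\ps{f}{h}=\ps{Rf}{\nabla h}$. Applying this $p$ times, starting from $h=A_pU$, we get
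\begin{equation}\label{adjoint}
A_p^*=\Sym_p\Pi R^p,
\end{equation}
where $\Sym_p$ symmetrizes the last $p$ indices.

\smallskip
\emph{A sequence of approximate eigenfunctions.} Choose a nonzero $F_0\in\mathcal D$ with $\Pi F_0=0$ and $\|F_0\|^2\ge\frac34\en(F_0)$. Put $F_k=R^kF_0$ and $v_k=\|(\id-\Pi)F_k\|^2$. By Fact~\ref{bochner}, the components of $F_k$ belong to $\mathcal D$ and
\begin{equation}\label{step}
\en(F_{k+1})\le v_k-t\,v_{k+1}.
\end{equation}
As long as $v_k>0$, define
$$\beta_k=\frac{v_k}{\en(F_k)},\qquad\delta_k=\frac{\|F_{k+1}-\beta_k\nabla F_k\|^2}{v_k},\qquad\mu_{k+1}=\frac{|\Pi F_{k+1}|^2}{v_k},\qquad r_{k+1}=\frac{v_{k+1}}{v_k}.$$
We have $\beta_0\ge\frac34$, and $\beta_k\le1$ because $\CP(g)=1$. Since $\ps{F_{k+1}}{\nabla F_k}=v_k$, expanding the square in $\delta_k$ gives
\begin{equation}\label{ratio}
r_{k+1}=\beta_k+\delta_k-\mu_{k+1}.
\end{equation}
If $r_{k+1}>0$, then~\eqref{step} reads $\beta_{k+1}^{-1}\le r_{k+1}^{-1}-t$, whence $\beta_{k+1}\ge r_{k+1}+t\,r_{k+1}^2$.

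Put $M_m=\mu_1+\cdots+\mu_m$ and $M_0=0$. We shall prove by induction on $m\ge1$ that
\begin{equation}\label{claim}
M_m\le\tfrac14\qquad\textrm{and}\qquad r_m\ge\tfrac12.
\end{equation}
So assume that $r_1,\ldots,r_{m-1}\ge\frac12$. Summing the previous relations, we find
\begin{equation}\label{tele}
1\ge\beta_{m-1}\ge\frac34+\sum_{j=0}^{m-2}\delta_j-M_{m-1}+\frac{t(m-1)}4.
\end{equation}
This bounds the defects $\delta_j$ by the means $\mu_k$. We now need a bound in the other direction.

\smallskip
\emph{Approximate symmetry.} For $j\ge1$, let $\tau_j$ exchange the indices $j$ and $j+1$. The tensor $\nabla F_j$ is a Hessian in these two indices, so $\|(\id-\tau_j)F_{j+1}\|\le2\sqrt{\delta_jv_j}$. Since $R$ is a contraction and does not act on the existing indices, the same bound holds for $\|(\id-\tau_j)F_i\|$ whenever $i>j$.

Fix $1\le k\le m$, and let $p\ge1$ satisfy $3p\le k$. Every permutation of $2p$ consecutive indices is a product of adjacent transpositions, each of them used at most $2p$ times. Also $v_j\le2^{k-1-j}v_{k-1}$ for $j<k$. The triangle inequality then gives
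\begin{equation}\label{asym}
y_p:=\varepsilon^p\,\|(\id-\Sym_{2p})F_{k-p}\|\le4p\,(2^{3/2}\varepsilon)^p\sqrt{v_{k-1}}\sum_{j=k-3p+1}^{k-p-1}\sqrt{\delta_j}.
\end{equation}

\smallskip
\emph{Estimate of the means.} For $p\le k$ let $X_p=\Sym_p\Pi F_k$. By~\eqref{adjoint}, $X_p=A_p^*F_{k-p}$. If $3p\le k$, the tensor $X=A_p^*\Sym_{2p}F_{k-p}$ is within distance $y_p$ of $X_p$, by~\eqref{small}. It is symmetric in its last $p$ indices, and in the $2p$ indices before them. Since $\Sym_{2p}X_p=X_{2p}$, Fact~\ref{kneser} gives
$$|X_p|\le4^p\,|X_{2p}|+(4^p+1)\,y_p.$$
We use this for $p=1,2,4,\ldots$, and stop at the first power of two $P=P(k)$ such that $3P>k$. Note that $P\le k$. The factors $4^{p'}$ for $p'<p$ multiply to $4^{p-1}$, so
$$|\Pi F_k|\le\frac12\sum_{p<P}16^p\,y_p+4^{P}|X_P|.$$
Here and below, $p$ and $P$ run over powers of two. As $A_P^*$ vanishes on constants,
$$|X_P|\le\varepsilon^P\sqrt{v_{k-P}}\le(\sqrt2\,\varepsilon)^P\sqrt{v_{k-1}}.$$
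Together with~\eqref{asym}, this yields
$$\sqrt{\mu_k}\le\sum_{3p\le k}2p\,(46\varepsilon)^p\sum_{j=k-3p+1}^{k-p-1}\sqrt{\delta_j}+(6\varepsilon)^{P(k)}.$$

Take the Euclidean norm over $1\le k\le m$. The inner sum has fewer than $2p$ terms, and each $P$ occurs for fewer than $3P$ values of $k$. For $\varepsilon=10^{-3}$ we have $\sum_p4p^2(46\varepsilon)^p\le\frac14$ and $\sum_P3P(6\varepsilon)^{2P}\le\frac1{16}$. Using~\eqref{tele} in the second step, we obtain
$$\sqrt{M_m}\le\frac14\Big(\sum_{j=0}^{m-2}\delta_j\Big)^{1/2}+\frac14\le\frac14\Big(\frac12+\sqrt{M_m}\Big)+\frac14.$$
Hence $M_m\le\frac14$. By~\eqref{ratio} and~\eqref{tele}, $r_m\ge\frac34-M_m\ge\frac12$. This proves~\eqref{claim}.

Now~\eqref{tele} holds for every $m$ and gives $t(m-1)\le2$, which is absurd.
\end{proof}

\section{Proof of the KLS inequality for matrix weights}

Let $g$ be \NN-log-concave with $\int g=\id$. We identify $H^{\otimes d}$ with the $L^2$ space of the weight $g(x_1)\otimes\cdots\otimes g(x_d)$ on $(\R^n)^d$. For $f_1,\ldots,f_d\in H$ put
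$$f_1\wedge\cdots\wedge f_d=\frac1{\sqrt{d!}}\sum_\pi{\rm sign}(\pi)\,f_{\pi(1)}\otimes\cdots\otimes f_{\pi(d)}.$$
The scalar product of two such vectors is the determinant of the scalar products of their factors. The constant function $\Psi=e_1\wedge\cdots\wedge e_d$ has norm one, so
$$\ps{g(x_1)\otimes\cdots\otimes g(x_d)\,\Psi}{\Psi}$$
is a probability density on $(\R^n)^d$. Let $(Y_1,\ldots,Y_d)$ have this density and put $Y=Y_1+\cdots+Y_d$. For a scalar function $\varphi$ we then have
\begin{equation}\label{isom}
\|\varphi(x_1+\cdots+x_d)\,\Psi\|^2=\E\,\varphi(Y)^2.
\end{equation}
The joint density need not be log-concave, but the law of the sum is.

\begin{prop}\label{center}
Let $\Gamma$ be a standard Gaussian vector independent of $Y$. For every $s>0$, the vector $Y+\sqrt s\,\Gamma$ has a smooth positive log-concave density. Moreover $g$ has finite moments of all orders.
\end{prop}

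\begin{proof}
By operations (2) and (3) of \S2, the weight
$$G(y,x_1,\ldots,x_d)=(2\pi s)^{-n/2}\,e^{-|y-x_1-\cdots-x_d|^2/2s}\;g(x_1)\otimes\cdots\otimes g(x_d)$$
is \NN-log-concave. Its integral $\alpha(y)$ in $x_1,\ldots,x_d$ is smooth, and it is \NN-log-concave by the matrix Pr\'ekopa theorem.

A change of variables shows that $\alpha(y)$ commutes with the permutations of the tensor factors. The antisymmetric tensors in $(\R^d)^{\otimes d}$ form the line spanned by $\Psi$. Hence $\alpha(y)\Psi=h(y)\Psi$, where $h$ is the density of $Y+\sqrt s\,\Gamma$. It follows that $\theta^\alpha_{j,k}\Psi=(\partial_j\partial_k\log h)\Psi$. Testing~\eqref{nak} on $u_j=\xi_j\Psi$, with $\xi\in\R^n$, shows that $\log h$ is concave.

A log-concave density decays exponentially, so $\E\,e^{\xi\cdot Y}<\infty$ for small $\xi$. The matrices $Z_\rho=\int_{|x|\le\rho}e^{\xi\cdot x}g\,dx$ are positive and increase with $\rho$. They satisfy
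$$\det Z_\rho=\ps{Z_\rho^{\otimes d}\Psi}{\Psi}\le\E\,e^{\xi\cdot Y}.$$
So they remain bounded, which gives the moments.
\end{proof}

Put $\kappa=K(n,1)\,\|\Cov(Y)\|$. We apply the definition of $K(n,1)$ to $Y+\sqrt s\,\Gamma$ and let $s\to0$. This gives, for every polynomial $\varphi$,
$$\Var\varphi(Y)\le\kappa\,\E|\nabla\varphi(Y)|^2.$$
For $T\in\Sym^p(\R^n)$, let $B_pT$ be the scalar Appell polynomial of $Y$. It is defined by $\nabla^p(B_pT)=T$ and $\E\,\nabla^j(B_pT)(Y)=0$ for $j<p$. Iterating the last inequality, we get
\begin{equation}\label{scalar}
\E\,(B_pT)(Y)^2\le\kappa^p\,|T|^2.
\end{equation}

\begin{fact}[Comparing the two families]\label{slater}
For $p\ge1$ and $T\in\Sym^p(\R^n)$,
$$\sum_{i=1}^d\|A_p(e_i\otimes T)\|^2\le\E\,(B_pT)(Y)^2,$$
with equality when $p=1$.
\end{fact}

\begin{proof}
For small $\xi$ let $Z(\xi)=\int e^{\xi\cdot x}g\,dx$, so that $\det Z(\xi)=\E\,e^{\xi\cdot Y}$. We have the Taylor expansions in $\xi$
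$$e^{\xi\cdot x}Z(\xi)^{-1}u=\sum_{p\ge0}A_p(u\otimes\xi^{\otimes p})(x),\qquad\frac{e^{\xi\cdot y}}{\det Z(\xi)}=\sum_{p\ge0}B_p(\xi^{\otimes p})(y).$$
Indeed, $\partial_j$ multiplies the first function by $\xi_j$, and its projection on the constants is $u$ for every $\xi$. So its homogeneous terms satisfy the conditions defining $A_p$. The second expansion is checked in the same way.

Since $\Psi$ has top degree, $Z(\xi)^{-1}e_1\wedge\cdots\wedge Z(\xi)^{-1}e_d=\Psi/\det Z(\xi)$. With $y=x_1+\cdots+x_d$, it follows that
$$\frac{e^{\xi\cdot y}}{\det Z(\xi)}\,\Psi=\big(e^{\xi\cdot x}Z(\xi)^{-1}e_1\big)\wedge\cdots\wedge\big(e^{\xi\cdot x}Z(\xi)^{-1}e_d\big).$$
The terms of degree $p$ in $\xi$ give
\begin{equation}\label{expand}
B_p(\xi^{\otimes p})(y)\,\Psi=\sum_{p_1+\cdots+p_d=p}A_{p_1}(e_1\otimes\xi^{\otimes p_1})\wedge\cdots\wedge A_{p_d}(e_d\otimes\xi^{\otimes p_d}).
\end{equation}

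For $h_1,\ldots,h_d\in H$ orthogonal to the constants, put
$$\Lambda(h_1,\ldots,h_d)=\sum_{i=1}^de_1\wedge\cdots\wedge e_{i-1}\wedge h_i\wedge e_{i+1}\wedge\cdots\wedge e_d.$$
This vector has squared norm $\sum_i\|h_i\|^2$. In~\eqref{expand}, every factor with $p_i\ge1$ is orthogonal to the constants. So the terms with at least two nonzero $p_i$ are orthogonal to the range of $\Lambda$. The projection of $(B_pT)(y)\Psi$ on this range is therefore
$$\Lambda\big(A_p(e_1\otimes T),\ldots,A_p(e_d\otimes T)\big).$$
We have shown this for $T=\xi^{\otimes p}$, and it extends to all $T$ by linearity. Now take norms and use~\eqref{isom}. When $p=1$, no term has been discarded.
\end{proof}

We can now finish the proof of Theorem~\ref{kls}. Assume first that $g$ is uniformly \NN-log-concave. The case $p=1$ of Fact~\ref{slater} gives $\|\Cov(Y)\|\le d\,\CL(g)$, that is,
$$\kappa\le d\,K(n,1)\,\CL(g).$$
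For $U=\sum_ie_i\otimes T_i$, Fact~\ref{slater} and~\eqref{scalar} give $\|A_pU\|\le\kappa^{p/2}\sum_i|T_i|\le\sqrt d\,\kappa^{p/2}|U|$. Take the integer $p$ provided by Theorem~\ref{crit}. Recalling~\eqref{easy}, we have
$$\big(10^{-6}\,\CP(g)\big)^p\le\min\big\{\CP(g)^{p-1}\CL(g),\ d\,\kappa^p\big\},$$
and $\CP(g)$ is finite by Fact~\ref{bochner}. If $10^{6p}\le d$, the first bound gives $\CP(g)\le d\,\CL(g)$. Otherwise $d^{1/p}<10^6$, and the second bound gives $\CP(g)\le10^{12}\kappa$. Since $K(n,1)\ge1$, in both cases
$$\CP(g)\le10^{12}\,d\,K(n,1)\,\CL(g).$$

For a general weight $g$, apply this to $g_t=e^{-t|x|^2/2}g$, after normalization, and let $t\to0$. The second moments of $g$ are finite by Proposition~\ref{center}, so $\CL(g_t)\to\CL(g)$. For a fixed $F\in\mathcal D$ we have $\Var_{g_t}(F)\to\Var_g(F)$ and $\en_{g_t}(F)\le\en_g(F)$. The inequality thus passes to the limit. \qed

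\section{Proof of the spectral comparison for $\dbar$}

We take the forms $d\overline z_J$ to be orthonormal, and $\|\cdot\|$ is now the unweighted $L^2$ norm on $\Omega$. We use two classical estimates, valid on every bounded pseudoconvex domain.

The first plays the role of Fact~\ref{bochner}. If the $(0,q)$-form $\alpha=\sum_J\alpha_J\,d\overline z_J$ belongs to $\Dom(\dbar)\cap\Dom(\dbar^*)$, then
\begin{equation}\label{mk}
\sum_J\|\dbar\alpha_J\|^2\le\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2.
\end{equation}
For smooth domains this follows from the Morrey-Kohn identity; for the general case see~\cite[Corollary~2.13]{S}.

The second is H\"ormander's estimate~\cite[Lemma~4.4.1]{H}. Let $\varphi$ be smooth on $\C^n$, and assume that the least eigenvalue $\gamma(z)$ of its complex Hessian is positive. Let $P_\varphi$ be the orthogonal projection of $L^2(\Omega,e^{-\varphi})$ onto the holomorphic functions. If $f$ and $\dbar f$ are square integrable, then
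\begin{equation}\label{horm}
\int_\Omega|f-P_\varphi f|^2e^{-\varphi}\le2\int_\Omega|\dbar f|^2\,\gamma^{-1}e^{-\varphi}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{dbar}]
Let $E_\lambda$ be the spectral subspace of $\Box_q$ for $[0,\lambda]$. Every $\omega\in\mathcal B_q$ is $\dbar$-closed, so $\dbar S_q\omega=\omega$ and $\|S_q\omega\|^2=\ps{N_q\omega}{\omega}$. If $\omega$ is orthogonal to $E_\lambda$, this is at most $\lambda^{-1}\|\omega\|^2$. The first inequality follows.

For the second, let $t\ge1$, to be chosen later, and $m=n+3$. The constants $c,C$ depend only on $n$. Let $\mathcal A$ be the set of points of the lattice $t^{-1/2}\mathbb Z^{2n}$ within distance $\sqrt{2n/t}$ of $\Omega$. It has at most $Ct^n$ elements. For $a\in\mathcal A$ put
$$w_a(z)=e^{-\varphi_a(z)}=(1+t|z-a|^2)^{-m}.$$
The least eigenvalue of the complex Hessian of $\varphi_a$ is $\gamma_a=mt\,(1+t|z-a|^2)^{-2}$. Since $2(m-2)>2n$, the lattice sums below converge uniformly, and on $\Omega$ we have
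\begin{equation}\label{weights}
c\le\sum_aw_a\le C,\qquad\sum_a\frac{w_a}{\gamma_a}\le\frac Ct,\qquad|\partial w_a|\le m\sqrt t\,w_a,\qquad ct^{-m}\le w_a\le1.
\end{equation}
Write $\|\cdot\|_a$ for the $L^2(\Omega,w_a)$ norm. Let $P_a$ be the projection $P_{\varphi_a}$ applied to each coefficient of a form. It is a linear map into $\mathcal B_q$.

Let $s>0$ and suppose that $\dim E_\lambda>|\mathcal A|\,\nu(s)$. Choose a subspace $V\subset\mathcal B_q$ of codimension $\nu(s)$ on which $S_q$ has norm at most $s$. Counting dimensions, we find $\alpha\in E_\lambda$ with $\|\alpha\|=1$ such that $\omega_a:=P_a\alpha\in V$ for all $a\in\mathcal A$. By~\eqref{weights} and orthogonality,
\begin{equation}\label{split}
c\le\sum_a\|\alpha\|_a^2=\sum_a\|\alpha-\omega_a\|_a^2+\sum_a\|\omega_a\|_a^2.
\end{equation}

The first sum is small because the weights have large curvature. Indeed, \eqref{horm}, \eqref{weights} and~\eqref{mk} give
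$$\sum_a\|\alpha-\omega_a\|_a^2\le\frac Ct\sum_J\|\dbar\alpha_J\|^2\le\frac{C\lambda}t.$$

The second sum is small because $\omega_a$ has a small primitive. Multiplication by $w_a$ preserves $\Dom(\dbar^*)$, so, with unweighted scalar products,
$$\|\omega_a\|_a^2=\ps{w_a\alpha}{\omega_a}=\ps{\dbar^*(w_a\alpha)}{S_q\omega_a}\le s\,\|\dbar^*(w_a\alpha)\|\,\|\omega_a\|.$$
By~\eqref{weights}, $\|\omega_a\|\le Ct^{m/2}\|\omega_a\|_a$, and $|\dbar^*(w_a\alpha)|\le w_a\,(|\dbar^*\alpha|+m\sqrt t\,|\alpha|)$ pointwise. Hence
$$\sum_a\|\omega_a\|_a^2\le Cs^2t^m\sum_a\|\dbar^*(w_a\alpha)\|^2\le Cs^2t^m(\lambda+t).$$

Take $t=C'\lambda$ with $C'$ large, and then $s=c'\lambda^{-(m+1)/2}$ with $c'$ small, both depending only on $n$. The right side of~\eqref{split} is then less than $c$, a contradiction. So $\mathcal N(\lambda)\le|\mathcal A|\,\nu(s)$ for these values, which is the second inequality.

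The operator $N_q$ is compact exactly when $\mathcal N$ is always finite. The restriction of $S_q$ to $\mathcal B_q$ is compact exactly when $\nu$ is always finite. Membership in some Schatten class corresponds to polynomial growth of $\mathcal N(\lambda)$ as $\lambda\to\infty$, respectively of $\nu(1/\lambda)$. These properties are invariant under dilations of $\Omega$, so the last assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By~\eqref{hankel}, b) says that $S_1$ is compact on $\mathcal B_1$. So a) and b) are equivalent by Theorem~\ref{dbar}. Let $T_j$ be multiplication by $z_j$ on the Bergman space. Then $T_j^*f=P(\overline z_jf)$, and so $\|H_{\overline z_j}f\|^2=\|T_jf\|^2-\|T_j^*f\|^2$. This means that
$$H_{\overline z_j}^*H_{\overline z_j}=T_j^*T_j-T_jT_j^*,$$
which shows that b) and c) are equivalent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} E. Akbas and S. Sra, \emph{A proof of the Matrix Spencer conjecture}, arXiv:2608.28816.

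\bibitem{BK} N. Bansal and Y. Kook, \emph{A simpler proof of the Matrix Spencer theorem}, arXiv:2609.16100.

\bibitem{BC} F. Barthe and D. Cordero-Erausquin, \emph{Invariances in variance estimates}, Proc. Lond. Math. Soc. 106 (2013).

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, preprint on the Kannan-Lov\'asz-Simonovits conjecture (2026).

\bibitem{CD} D. Catlin and J. D'Angelo, \emph{Positivity conditions for bihomogeneous polynomials}, Math. Res. Lett. 4 (1997).

\bibitem{CS1} M. \c{C}elik and S. \c{S}ahuto\u{g}lu, \emph{On compactness of the $\dbar$-Neumann problem and Hankel operators}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem{CS2} M. \c{C}elik and S. \c{S}ahuto\u{g}lu, \emph{Compactness of the $\dbar$-Neumann operator and commutators of the Bergman projection with continuous functions}, J. Math. Anal. Appl. 409 (2014).

\bibitem{CE} D. Cordero-Erausquin, \emph{On matrix-valued log-concavity and related Pr\'ekopa and Brascamp-Lieb inequalities}, Adv. Math. 351 (2019).

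\bibitem{E} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013).

\bibitem{Fu} S. Fu, \emph{Hearing the type of a domain in $\C^2$ with the $\dbar$-Neumann Laplacian}, Adv. Math. 219 (2008).

\bibitem{FS1} S. Fu and E. Straube, \emph{Compactness of the $\dbar$-Neumann problem on convex domains}, J. Funct. Anal. 159 (1998).

\bibitem{FS2} S. Fu and E. Straube, \emph{Compactness in the $\dbar$-Neumann problem}, in Complex Analysis and Geometry (Columbus, 1999), de Gruyter, 2001.

\bibitem{H} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995).

\bibitem{K} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023).

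\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965).

\bibitem{L} L. Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory 25 (1979).

\bibitem{R} H. Raufi, \emph{Log concavity for matrix-valued functions and a matrix-valued Pr\'ekopa theorem}, arXiv:1311.7343.

\bibitem{SaZ} S. \c{S}ahuto\u{g}lu and Y. Zeytuncu, \emph{On compactness of Hankel and the $\dbar$-Neumann operators on Hartogs domains in $\C^2$}, J. Geom. Anal. 27 (2017).

\bibitem{SZ} Z. Song and X. Zhang, preprint on the KLS constant (2026).

\bibitem{S} E. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Mathematical Society, 2010.

\bibitem{T} D. J. Thouless, \emph{Stability conditions and nuclear rotations in the Hartree-Fock theory}, Nuclear Phys. 21 (1960).

\end{thebibliography}

\end{document}
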